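\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}

\def\End{\operatorname{End}\nolimits}
\def\Hom{\operatorname{Hom}\nolimits}
\def\Bl{\operatorname{Bl}\nolimits}
\def\Spec{\operatorname{Spec}\nolimits}
\def\Nm{\operatorname{Nm}\nolimits}
\def\sEnd{\mathop{\mathcal{E}\mathit{nd}}\nolimits}
\def\sHom{\mathop{\mathcal{H}\mathit{om}}\nolimits}
\def\Dqc{D_{\mathrm{qc}}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\title[Homotopy types of Fourier--Mukai partners]
{Infinitely many homotopy types of Fourier--Mukai partners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

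\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$. A
{\bf Fourier--Mukai partner} of $X$ is a smooth projective variety over
$k$ whose bounded derived category of coherent sheaves is equivalent to
that of $X$ as a $k$-linear triangulated category.

Kawamata \cite{Ka2} conjectured that, for $k=\CC$, every $X$ has only
finitely many partners up to isomorphism. There are at most countably
many \cite{AT}, and the conjecture holds in dimension at most two
\cite{BM,Ka2}, for varieties with ample or antiample canonical bundle
\cite{BO2}, and for minimal varieties of general type \cite{Ka2,BCHM}.

In general it is false. Lesieutre \cite{Le1} obtained infinitely many
derived equivalent threefolds by blowing up $\PP^3$ at configurations
of eight points related by Cremona transformations. However, these
threefolds belong to a single smooth family, so they are all
diffeomorphic, and a configuration defined over a finite field has a
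finite orbit. Two forms of the finiteness problem therefore survive,
and as far as we know both have remained open. Do the partners of a
variety always form a bounded family, or at least have finitely many
topological types? And is the conjecture true over finite fields?

We show that the answers are negative. Over an arbitrary field we give
an explicit threefold, a $\PP^1$-bundle over a del Pezzo surface of
degree seven, with an infinite sequence of partners whose cohomology
rings are pairwise non-isomorphic (Theorem~\ref{rational}). A bounded
family can contain only finitely many of them, and over $\CC$ no two of
them have the same rational homotopy type. Over an algebraically closed
field there are such sequences in every dimension $n\geq3$ and every
Kodaira dimension less than $n$ (Theorem~\ref{kodaira}).

The idea of looking for unbounded invariants comes from Rickard's paper \cite{Ri} on the corresponding
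problem for blocks of finite groups. Given a projective module $Q$ over
a symmetric algebra, he repeatedly applies a two-term tilting complex,
due to Okuyama and himself, which leaves $E=\End(Q)$ unchanged but
replaces the $E$-modules $\Hom(Q,P)$, for the remaining projectives
$P$, by their syzygies. When the syzygies grow, the resulting algebras
have unbounded Cartan invariants. The point is that the syzygy functor
is a symmetry of $E$ only stably, so that applying it to the data
attached to $E$ preserves the derived category without preserving the
algebra.

Our construction resembles his: the part of $E$ is played by a threefold $W$, and that of the
module by a curve in $W$, which we attach by blowing it up. The same
two-term tilt, carried out over a base, leaves $W$ unchanged and moves
the curve by a birational involution. On iterating, the degrees of the
curve satisfy a linear recurrence and grow without bound. Triple
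intersection numbers take the place of Cartan invariants.

The geometric ingredients have their own history. Each step is a flop,
and the derived invariance of threefold flops is due to Bondal and
Orlov \cite{BO1} and Bridgeland \cite{Br}. We use Van den Bergh's proof
by tilting bundles \cite{VdB}; the general relation between flops and
mutation of such bundles is in \cite{We}. Infinite sequences of flops
in genus one fibrations appear in \cite{Ka1}, and involutions of the
kind we use are studied in \cite{CO}. Blowing up a subvariety in order
to destroy symmetries is a device used for a different purpose in
\cite{Le2}, and cubic forms of blow-ups are studied in \cite{CT}.

\section{The main theorem}

Throughout, $k$ is a field with algebraic closure $\bar k$, and
varieties are geometrically integral. We use the same symbol for a
divisor class and its pullbacks. We write $\Dqc(X)$ for the derived
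category of complexes with quasi-coherent cohomology. If $X$ is smooth
and projective, its subcategory of compact objects is the bounded
derived category $D^b(X)$ of coherent sheaves \cite{Ne}.

Choose a prime $\ell$ invertible in $k$ and an embedding
$\QQ_\ell\subset\CC$. By the {\bf cohomology ring} of $X$ we mean the
graded $\CC$-algebra
$$
H^*(X)=H^*_{\text{\'et}}(X_{\bar k},\QQ_\ell)\otimes_{\QQ_\ell}\CC,
$$
and we ignore Tate twists. For $k=\CC$ this is isomorphic to singular
cohomology with complex coefficients.

A set of smooth projective varieties is {\bf bounded} if, over
$\bar k$, they all occur as closed fibres of one projective morphism of
schemes of finite type. By stratifying the base we may replace this
morphism by finitely many smooth projective morphisms with connected
bases. So, by smooth and proper base change, the members of a bounded
set have only finitely many cohomology rings up to isomorphism.

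We need the following standard relative form of tilting theory
(compare \cite[\S3.3]{VdB}).

\begin{lemma}\label{tilt}
  Let $f:X\to Y$ be a projective morphism of varieties and $\cT$ a
  vector bundle on $X$. Suppose that $R^if_*\sEnd(\cT)=0$ for $i>0$,
  and that $Y$ is covered by affine open sets $V$ for which $\cT$
  generates $\Dqc(f^{-1}V)$. Put $\cA=f_*\sEnd(\cT)$. Then
  $$
  Rf_*\sHom(\cT,-):\Dqc(X)\to\Dqc(Y,\cA)
  $$
  is an equivalence.
\end{lemma}

\begin{proof}
  The functor has left adjoint $f^{-1}(-)\otimes^L_{f^{-1}\cA}\cT$, and
  both functors commute with restriction to open subsets of $Y$. It is
  therefore enough to show that the unit and counit are invertible over
  each $V$. There $\cT$ is a compact generator without higher
  self-extensions, so $R\Hom(\cT,-)$ is an equivalence onto the derived
  category of its endomorphism ring \cite[\S4.3]{Ke}.
\end{proof}

Let $S$ be a smooth projective surface and $L$ an ample divisor on $S$.
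Let $H_1$ and $H_2$ be the classes of a point on the first two factors
of $\PP^1\times\PP^1\times S$, and let
$$
W\subset\PP^1\times\PP^1\times S
$$
be a smooth divisor of class $2H_1+2H_2+L$. Write $\pi:W\to S$ for the
projection and, for $i=1,2$, write $p_i:W\to\PP^1\times S$ for the
projection that forgets the $i$th factor. We call $W$
{\bf admissible} if $p_1$ and $p_2$ have only finitely many fibres of
positive dimension.

Assume that $W$ is admissible. Let $\Sigma\subset S$ be the finite set
of images under $\pi$ of these fibres, and put
$$
U=\pi^{-1}(S\setminus\Sigma).
$$
Admissibility rules out two-dimensional fibres of $\pi$, so
$W\setminus U$ has dimension at most one.

We concentrate on $p=p_1$, as everything has a counterpart for $p_2$.
Let $B=\PP^1\times S$ be its target and $N=2H_2+L$, a divisor class on
$B$. Pushing forward to $B$ the twists of the sequence
$$
0\to\cO(-2H_1-N)\to\cO_{\PP^1\times B}\to\cO_W\to0,
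$$
we find that
\begin{equation}\label{vanish}
  R^ip_*\cO_W(jH_1)=0\qquad(i>0,\ j\geq-1),
\end{equation}
that $p_*\cO_W(H_1)\cong\cO_B^2$, and that there is an exact sequence
$$
0\to\cO_B\to p_*\cO_W\to\cO_B(-N)\to0.
$$
Thus $\overline W=\Spec_B(p_*\cO_W)$ is finite and flat of degree two
over $B$. In any characteristic it has an involution $\bar\sigma$ over
$B$, given on functions by $h\mapsto\operatorname{tr}(h)-h$. The
natural map $g:W\to\overline W$ contracts the finitely many
one-dimensional fibres of $p$ and is an isomorphism on their complement
$W^\circ$. So $\bar\sigma$ induces an involution $\sigma_1$ of
$W^\circ$. It commutes with $\pi$, and hence restricts to an
automorphism of $U$.

For a line bundle $\cM$ on $W^\circ$ we have
$\cM\otimes\sigma_1^*\cM\cong p^*\Nm(\cM)$, where the norm is
$\Nm(\cM)\cong\det(p_*\cM)\otimes\det(p_*\cO)^{-1}$. By the calculation
above, the norm of $\cO(H_1)$ is $\cO(N)$. Therefore, on $W^\circ$,
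\begin{equation}\label{reflect}
  \sigma_1^*H_1=2H_2+L-H_1,\qquad \sigma_1^*H_2=H_2,\qquad
  \sigma_1^*L=L.
\end{equation}
In the same way $p_2$ gives an involution $\sigma_2$ of $U$ over $S$,
satisfying these formulas with $H_1$ and $H_2$ interchanged.

\begin{prop}\label{step}
  Let $Z$ be a smooth projective curve contained in $U$, and let
  $i\in\{1,2\}$. Then $\Bl_ZW$ and $\Bl_{\sigma_i(Z)}W$ are derived
  equivalent. So are their products with any smooth projective
  variety.
\end{prop}

\begin{proof}
  We may take $i=1$. Put $X=\Bl_ZW$, $X'=\Bl_{\sigma_1(Z)}W$ and
  $\overline X=\Bl_{g(Z)}\overline W$. Since both centres lie in
  $W^\circ$, the maps $g$ and $\bar\sigma g$ induce morphisms
  $$
  f:X\to\overline X,\qquad f':X'\to\overline X
  $$
  over $B$. There is a finite set $\Theta\subset\overline X$ over whose
  complement both are isomorphisms, and near $\Theta$ they coincide
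  with $g$ and $\bar\sigma g$. Consider the bundles
  $$
  \cT=\cO_X\oplus\cO_X(H_1),\qquad
  \cT'=\cO_{X'}\oplus\cO_{X'}(N-H_1).
  $$

  We check the hypotheses of Lemma~\ref{tilt} for $(f,\cT)$ and
  $(f',\cT')$. They are local on $\overline X$, so we may disregard the
  twist by $N$. As $\overline W\to B$ is finite, the vanishing of
  higher direct images follows from (\ref{vanish}) with $j=-1,0,1$.
  Over a small affine open subset of $\overline X$, the line bundle
  $\cO(H_1)$ is ample on both $X$ and $X'$, so its powers generate
  $\Dqc$ \cite{Ne}. The twists of the exact sequence
  \begin{equation}\label{euler}
    0\to\cO(-H_1)\to\cO^2\to\cO(H_1)\to0
  \end{equation}
  show that any two consecutive powers generate all the others. So
  $\cT$ and $\cT'$ are generators.

  Over $\overline X\setminus\Theta$, the isomorphism $f'^{-1}f$ is the
  lift of $\sigma_1$, and by (\ref{reflect}) it pulls $\cT'$ back to
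  $\cT$. Hence the sheaves of algebras $f_*\sEnd(\cT)$ and
  $f'_*\sEnd(\cT')$ are isomorphic on $\overline X\setminus\Theta$.
  Each is the direct image of its restriction to this open set, because
  $X$ and $X'$ are smooth and the preimages of $\Theta$ have
  codimension two. So they are isomorphic on $\overline X$.
  Lemma~\ref{tilt} now gives a $k$-linear equivalence
  $\Dqc(X)\simeq\Dqc(X')$, and passing to compact objects gives
  $D^b(X)\simeq D^b(X')$.

  For products with $Y$, apply the same argument to
  $f\times\mathrm{id}_Y$, $f'\times\mathrm{id}_Y$ and the pullbacks of
  $\cT$ and $\cT'$.
\end{proof}

Let us compare this with \cite{Ri}. By (\ref{vanish}), over an affine
open subset of $\overline W$ every map $\cO\to\cO(H_1)$ factors through
the middle term of (\ref{euler}). So $\cO\oplus\cO(-H_1)$ is, up to
shift, the Okuyama--Rickard tilt of $\cO\oplus\cO(H_1)$ at the summand
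$\cO$, and $g_*\cO(-H_1)$ is a syzygy of $g_*\cO(H_1)$. Repeating this
one tilt brings us back to $X$, as in the periodic cases of \cite{Ri}.
But the proposition applies again to the new curve with either value of
$i$, and we get growth by alternating.

So fix a smooth projective curve $Z\subset U$ with
$$
\lambda=L\cdot Z>0.
$$
Put $Z_0=Z$, and let $Z_{t+1}$ be $\sigma_1(Z_t)$ for $t$ even and
$\sigma_2(Z_t)$ for $t$ odd. All these curves lie in $U$, so the
threefolds
$$
X_t=\Bl_{Z_t}W\qquad(t\geq0)
$$
are derived equivalent to one another.

Define integers $a_t$ by $a_0=H_1\cdot Z$, $a_1=H_2\cdot Z$ and
$$
a_t+a_{t+2}=2a_{t+1}+\lambda.
$$
By (\ref{reflect}) and induction, $(H_1\cdot Z_t,H_2\cdot Z_t)$ is
$(a_t,a_{t+1})$ for $t$ even and $(a_{t+1},a_t)$ for $t$ odd. The
solution of the recurrence is
\begin{equation}\label{growth}
  a_t=a_0+(a_1-a_0)t+\lambda\binom t2.
\end{equation}
In particular $a_t\to\infty$, and $a_{t+1}/a_t$ tends to $1$ but is
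different from $1$ for large $t$.

It remains to detect this growth in the cohomology ring of $X_t$, with
no reference to the map $X_t\to W$. Let $e$ be the class of the
exceptional divisor. The weak Lefschetz theorem and the blow-up formula
give
$$
H^2(X_t)=\CC H_1\oplus\CC H_2\oplus H^2(S)\oplus\CC e.
$$
Since the $\sigma_i$ are automorphisms of $U$ over $S$, neither the
degree $\nu$ of the normal bundle of $Z_t$ nor the number
$\zeta\cdot Z_t$, for $\zeta\in H^2(S)$, depends on $t$. For
$D\in H^2(W)$ we have the usual formulas
\begin{equation}\label{blowup}
  D^2e=0,\qquad De^2=-D\cdot Z_t,\qquad e^3=-\nu.
\end{equation}
Interchange the names of $H_1$ and $H_2$ when $t$ is odd. Then the cube
of $\xi=xH_1+yH_2+\zeta-se$ is
\begin{equation}\label{cubic}
  F_t(\xi)=6xy\,(L\cdot\zeta)+6(x+y)\,\zeta^2
  -3s^2\left(a_tx+a_{t+1}y+\zeta\cdot Z\right)+\nu s^3,
\end{equation}
where $L\cdot\zeta$ and $\zeta^2$ are computed on $S$.

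\begin{prop}\label{forms}
  Each linear equivalence class of complex cubic forms contains $F_t$
  for only finitely many $t$.
\end{prop}

\begin{proof}
  We consider only $t$ so large that $0<a_t<a_{t+1}$. The form $F_t$
  has degree one in $x$, and the coefficient of $x$ is three times
  $$
  H_1\xi^2=2\left(\zeta+\tfrac12yL\right)^2-\tfrac12L^2y^2-a_ts^2.
  $$
  This is a nondegenerate quadratic form in $(y,\zeta,s)$, by
  Poincar\'e duality on $S$ and because $L^2>0$. So $[H_1]$ is an
  ordinary double point of the projective hypersurface $F_t=0$, and
  similarly so is $[H_2]$.

  Suppose the proposition is false. A hypersurface has only finitely
  many ordinary double points, so there is an infinite set $I$ such
  that any two of the forms $F_t$, $t\in I$, are related by a linear
  map preserving each of the lines $\CC H_1$ and $\CC H_2$.

  First suppose that $\dim H^2(S)\geq2$. The form $F_t$ and the two
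  lines determine the space
  $$
  \{\xi:H_1H_2\xi=0\}/(\CC H_1\oplus\CC H_2)\cong L^\perp\oplus\CC e,
  $$
  and they determine up to scalars the two nondegenerate quadratic
  forms
  $$
  H_1\xi^2=2\zeta^2-a_ts^2,\qquad H_2\xi^2=2\zeta^2-a_{t+1}s^2
  $$
  on it. As $L^\perp\neq0$, the eigenvalues of the second form relative
  to the first are $1$ and $a_{t+1}/a_t$. Rescaling the forms does not
  change the ratios of eigenvalues, so $a_{t+1}/a_t$ is constant for
  $t\in I$. This contradicts (\ref{growth}).

  Now suppose that $H^2(S)=\CC L$. Write $\zeta=zL$ and $d=L^2$. Then
  $$
  F_t=\alpha xy+\beta_1x+\beta_2y+\gamma,
  $$
  where
  \begin{align*}
    \alpha&=6dz, & \beta_1&=6dz^2-3a_ts^2,\\
    \gamma&=\nu s^3-3\lambda zs^2, & \beta_2&=6dz^2-3a_{t+1}s^2.
  \end{align*}
  A change of coordinates preserving the two lines is composed of a
  linear change of $(z,s)$, rescalings of $x$ and $y$, and additions to
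  $x$ and $y$ of linear forms in $(z,s)$. Operations of the last two
  kinds only multiply the binary forms $\alpha$ and
  $\beta_1\beta_2-\alpha\gamma$ by nonzero constants. Regard the zero
  of $\alpha$ as the point at infinity, and put $z=1$. Then
  $\frac19(\beta_1\beta_2-\alpha\gamma)$ becomes
  \begin{equation}\label{quartic}
    \Delta_t(s)=a_ta_{t+1}s^4-\tfrac23d\nu s^3
    -2d(a_t+a_{t+1}-\lambda)s^2+4d^2.
  \end{equation}
  We conclude that the multiset of roots of $\Delta_t$, up to affine
  transformations of $\CC$, is determined by $F_t$ and the two lines.
  So it is the same for all $t\in I$.

  By (\ref{growth}), $\Delta_t(s/\sqrt{a_t})$ tends to $(s^2-2d)^2$.
  Hence we can number the roots $r_1,\dots,r_4$ of $\Delta_t$ so that
  $$
  \frac{r_1-r_2}{r_1-r_3}\to0\qquad\text{and}\qquad
  \frac{r_3-r_4}{r_1-r_3}\to0
  $$
  as $t\to\infty$. These ratios take only finitely many values for
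  $t\in I$, so they vanish for large $t\in I$. For such $t$ we can
  write $\Delta_t=(2d+b_1s+b_2s^2)^2$. The coefficient of $s$ shows
  that $b_1=0$, and then those of $s^2$ and $s^4$ show that
  $(a_t+a_{t+1}-\lambda)^2=4a_ta_{t+1}$. But by (\ref{growth}) the
  difference of the two sides is
  $$
  (a_{t+1}-a_t)^2-2\lambda(a_t+a_{t+1})+\lambda^2
  =-\lambda^2t^2+O(t),
  $$
  and again we have a contradiction.
\end{proof}

The cohomology ring of $X_t$ determines $F_t$ up to linear equivalence
and a nonzero scalar, and over $\CC$ the scalar can be absorbed into
the variables. So Propositions~\ref{step} and~\ref{forms} together
prove our main theorem.

\begin{thm}\label{main}
  Let $S$ be a smooth projective surface over a field $k$, let $L$ be
  an ample divisor on $S$, and let $W\subset\PP^1\times\PP^1\times S$
  be an admissible smooth divisor of class $2H_1+2H_2+L$. Let
  $Z\subset W$ be a smooth projective curve whose image in $S$ is a
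  curve disjoint from $\Sigma$. Then the threefolds
  $X_0=\Bl_ZW,X_1,X_2,\dots$ are all derived equivalent, and each
  graded ring is isomorphic to $H^*(X_t)$ for only finitely many $t$.
  In particular, $\Bl_ZW$ has infinitely many Fourier--Mukai partners,
  and they do not form a bounded set.
\end{thm}

\section{Applications}

Before giving examples, we note why the smaller versions of the
construction give nothing. If $S$ is replaced by a curve and the $p_i$
are finite, then $\sigma_1$ and $\sigma_2$ are automorphisms of the
whole surface $W$, and moving a centre by them does not change the
blow-up. If $S$ is a surface but we blow up a point of $U$ rather than
a curve, then the varieties obtained lie in one family, parametrized by
$W$. And if $Z$ is a curve in a fibre of $\pi$, then $\lambda=0$. The
degrees $a_t$ are nonnegative whichever involution we apply first, so
(\ref{growth}) then forces them to be constant.

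For our first example let $k$ be any field, let $S=\PP^2$ and let $L$
be a line. Using coordinates $(v_0:v_1)$, $(w_0:w_1)$ and
$(u_0:u_1:u_2)$ on the three factors, define $W$ by
$$
u_0\,v_0^2w_0^2
+u_1\left(v_0^2w_1^2+v_0v_1w_0w_1+v_1^2w_0^2\right)
+u_2\,v_1^2w_1^2=0.
$$
The coefficients of $u_0$ and $u_2$ vanish together only where
$v_0=w_1=0$ or $v_1=w_0=0$, and there the coefficient of $u_1$ is
nonzero. So $W$ is a $\PP^1$-bundle over $\PP^1\times\PP^1$, and in
particular is smooth and rational.

The one-dimensional fibres of $p_1$ lie over the solutions of
$$
u_0w_0^2+u_1w_1^2=u_1w_0w_1=u_1w_0^2+u_2w_1^2=0.
$$
If $u_1\neq0$, then one of $w_0,w_1$ vanishes, and the outer equations
force the other to vanish too. So $u_1=0$, and there are just two
solutions: $w=(0:1)$, $u=(1:0:0)$, and $w=(1:0)$, $u=(0:0:1)$. The
equation of $W$ is symmetric in $v$ and $w$, so $W$ is admissible, with
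$$
\Sigma=\{(1:0:0),(0:0:1)\}.
$$

Let $Z$ be the fibre of $W\to\PP^1\times\PP^1$ over $v=w=(1:1)$. It
maps isomorphically to the line $u_0+3u_1+u_2=0$, which misses $\Sigma$
in every characteristic. So Theorem~\ref{main} applies, and $X_0$ is a
$\PP^1$-bundle over the blow-up of $\PP^1\times\PP^1$ at a point.

Here $a_0=a_1=\nu=0$ and $d=\lambda=1$, so that $a_t=\binom t2$, and
(\ref{quartic}) reads
$$
\Delta_t(s)=\tfrac14t^2(t^2-1)s^4-2(t^2-1)s^2+4.
$$
This allows us to distinguish all the $X_t$ with $t\geq2$.

Indeed, as a quadratic in $s^2$, the polynomial $\Delta_t$ has
discriminant $-4(t^2-1)$ and nonzero constant term, so it has four
distinct roots. Where $z=1$ we have
$$
6F_t=(6x+\beta_2)(6y+\beta_1)-9\Delta_t(s),
$$
so the surface $F_t=0$ is smooth there. Where $z=0$, the vanishing of
$\partial F_t/\partial x$ gives $s=0$, and then that of
$\partial F_t/\partial z$ gives $xy=0$. Thus $[H_1]$ and $[H_2]$ are
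the only singular points. Interchanging them does not affect
$\Delta_t$, so by the proof of Proposition~\ref{forms} the ring
$H^*(X_t)$ determines the roots of $\Delta_t$ up to an affine
transformation. The roots have sum zero, so it determines them up to
scaling. Writing $\Delta_t=c_4s^4+c_2s^2+c_0$, it therefore determines
$$
\frac{c_2^2}{4c_0c_4}=1-\frac1{t^2}.
$$
We have proved the following.

\begin{thm}\label{rational}
  Over every field there is a $\PP^1$-bundle $X_0$ over a del Pezzo
  surface of degree seven which has Fourier--Mukai partners
  $X_2,X_3,\dots$ with pairwise non-isomorphic cohomology rings. All of
  them are rational threefolds of Picard number four.
\end{thm}

In particular Kawamata's conjecture fails over every finite field. The
open set $U$, the involutions and the curves $Z_t$ are all defined over
$\ZZ$, so each $X_t$ even comes from a smooth projective scheme over
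$\ZZ$.

The phenomenon is not confined to rational varieties. Let $k$ be
algebraically closed, let $S=\PP^1\times\PP^1$, and let $L$ have
bidegree $(2,2)$, $(2,3)$ or $(3,3)$. A general $W$ is smooth by
Bertini's theorem. It is admissible, because the one-dimensional fibres
of $p_i$ lie over the common zeros of three general sections of a very
ample line bundle on the threefold $\PP^1\times S$. Let $Z$ be the
intersection of two general very ample divisors on $W$. It is smooth
and connected, has $L\cdot Z>0$, and misses $W\setminus U$, which has
dimension at most one. So Theorem~\ref{main} applies. Since
$K_W=\pi^*(K_S+L)$ and $\pi_*\cO_W=\cO_S$, the Kodaira dimension of
$W$, and so of each $X_t$, is $0$, $1$ or $2$ respectively.

In all the examples so far $H^1(X_t)=0$. So if $Y$ is smooth and
projective of dimension $n-3$, then
$H^2(X_t\times Y)=H^2(X_t)\oplus H^2(Y)$, and the $n$th power of
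$\xi+\eta$ is
$$
\binom n3F_t(\xi)\,\eta^{n-3}.
$$
This polynomial is nonzero, so it has only finitely many cubic factors
up to scalars. Moreover, two forms in the same number of variables are
equivalent if they become so after adding unused variables, as one sees
by factoring out the largest subspace along which each is constant.
Hence Proposition~\ref{forms} shows that each ring is isomorphic to
$H^*(X_t\times Y)$ for only finitely many $t$. The varieties
$X_t\times Y$ are derived equivalent by Proposition~\ref{step}. Taking
for $Y$ a product of curves of genus one or two, we obtain:

\begin{thm}\label{kodaira}
  Let $k$ be algebraically closed, $n\geq3$ and
  $\kappa\in\{-\infty,0,1,\dots,n-1\}$. There is a smooth projective
  variety of dimension $n$ and Kodaira dimension $\kappa$ whose
  Fourier--Mukai partners have infinitely many different cohomology
  rings, and so do not form a bounded set.
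\end{thm}

Over $\CC$, if we ask only for unboundedness, the special form of $W$
can be dispensed with. Recall that a {\bf marked minimal model} of $W$
is a birational map from $W$ to a projective $\QQ$-factorial terminal
variety with nef canonical class, taken up to isomorphism of the
target.

\begin{prop}
  Let $W$ be a smooth complex projective threefold with $K_W$ nef and
  with infinitely many marked minimal models. Let $Z$ be the
  intersection of two very general members of a very ample linear
  system $|H|$. Then the Fourier--Mukai partners of $\Bl_ZW$ do not
  form a bounded set.
\end{prop}

\begin{proof}
  By \cite{Ko}, every marked minimal model $W\dashrightarrow W_i$ is a
  composite of flops, and threefold flops preserve smoothness. Only
  countably many finite sequences of flops start from $W$, and each
  changes nothing outside a finite union of curves in $W$. The curve
  $Z$ misses all of these. Let $Z_i\subset W_i$ be its image and put
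  $Y_i=\Bl_{Z_i}W_i$. Then $Y_i$ is obtained from $\Bl_ZW$ by flops.
  Two crepant resolutions of a projective threefold with terminal
  singularities are derived equivalent \cite[Theorem 1.1]{Br}, so every
  $Y_i$ is a partner of $\Bl_ZW$.

  Suppose that the $Y_i$ form a bounded set. Then there are a constant
  $C$ and very ample divisors $A_i=D_i-s_ie$ on $Y_i$ with
  $A_i^2K_{Y_i}\leq C$. Here $s_i$ is a positive integer and $D_i$ is
  an effective divisor class on $W_i$. As $K_{Y_i}=K_{W_i}+e$ and
  $K_{W_i}$ is nef, (\ref{blowup}) gives
  $$
  0<A_i^2e=s_i\left(2D_i\cdot Z_i-\nu s_i\right)\leq C,
  $$
  where $\nu$ is the degree of the normal bundle of $Z$. Both factors
  are positive integers, so $s_i$ and $D_i\cdot Z_i$ are bounded. The
  transform $D_i'$ of $D_i$ on $W$ is effective and has degree
  $D_i'H^2=D_i\cdot Z_i$, so it lies in one of finitely many classes in
  $H^2(W,\QQ)$.

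  The maps $Y_i\dashrightarrow Y_j$ are isomorphisms in codimension
  one, and so identify second cohomology groups. We have shown that for
  some $i\neq j$ the classes of $A_i$ and $A_j$ correspond. The
  transform of $A_j$ on $Y_i$ is then ample, and has the same section
  ring as $A_j$, so $Y_i\dashrightarrow Y_j$ is an isomorphism. Hence
  $W_i\dashrightarrow W_j$ is an isomorphism away from $Z_i$. It is
  also one near $Z_i$, so the two marked minimal models coincide, a
  contradiction.
\end{proof}

\section{Questions and concluding remarks}

Blowing up is essential to our construction, since it is the centre
that records how many steps have been taken. As a result none of our
examples is minimal. None is of general type either, as they are all
covered by curves of arithmetic genus one. So we have not touched the
following cases of Kawamata's conjecture, the first of which includes
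Calabi--Yau varieties.

\begin{question}
  Let $X$ be a smooth complex projective variety whose canonical class
  is nef, or is big. Do the Fourier--Mukai partners of $X$ form a
  finite set, or at least a bounded one?
\end{question}

The varieties in each of our sequences are birational to one another,
as are those of \cite{Le1}. One further weakening of the conjecture is
therefore consistent with all these examples.

\begin{question}
  Can the Fourier--Mukai partners of a smooth projective variety lie in
  infinitely many birational equivalence classes?
\end{question}

\end{document}
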